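\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\one{\mathbf 1}
\newcommand{\capa}{\mathrm{cap}}
\title{The Vertex Reinforced Jump Process on $\Z^d$ is recurrent at the critical point and diffusive above it}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
On $\Z^d$, $d\geq3$, the Vertex Reinforced Jump Process (VRJP) and the linearly Edge Reinforced Random Walk have a phase transition between recurrence and transience. We prove that it is continuous: both processes are recurrent at their critical point, in every dimension $d\geq 3$. We also describe the whole transient phase of the VRJP. There, the martingale associated with the random Schr\"odinger operator $H_\beta$ has moments of all orders, the process satisfies an invariance principle, and the integrated density of states of $H_\beta$ is $E^{d/2+o(1)}$ near $0$. Finally, the half-space has the same critical point as $\Z^d$, and for $d\geq4$ the critical points of thick slabs converge to it. These results prove conjectures of Berger, Legrand, Poudevigne and Sabot. They come from an inequality which bounds the lower tail of the martingale in terms of a capacity of the reinforced process.
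\end{abstract}

\section{Introduction}

The subject of this paper is the phase transition of the Vertex Reinforced Jump Process (VRJP) on $\Z^d$, $d\geq3$, and of the random Schr\"odinger operator which represents it. We first recall the model. Give each edge $\{i,j\}$ of a locally finite graph a weight $W_{i,j}>0$. The VRJP is the process $(Y_s)_{s\geq0}$ which, when it sits at $i$ at time $s$, moves to a neighbour $j$ at rate $W_{i,j}L_j(s)$, with
$$L_j(s)=1+\int_0^s\one\{Y_u=j\}\,du .$$

Sabot and Tarr\`es \cite{ST} showed that independent Gamma weights turn the VRJP into the Edge Reinforced Random Walk (ERRW) of Coppersmith and Diaconis. They also showed that, up to a time change, the VRJP is a Markov process in a random environment given by the $\mathbb H^{2|2}$ sigma model, a toy model for the Anderson transition \cite{DSZ,DS}. This environment is encoded by an operator $H_\beta=2\beta-W$ with a $1$-dependent potential \cite{STZ,SZ}. On $\Z^d$, $d\geq3$, both processes are recurrent for small weights \cite{DS,ST,ACK} and transient for large weights \cite{DSZ,ST,DST}. Poudevigne \cite{Pou} proved that the two regimes are separated by a single critical point.

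In dimension one, Rapenne and Sabot \cite{RS} constructed a continuous version of $H_\beta$ and computed its density of states, and they asked about higher dimensions. For $d\geq3$, one would look for a non-trivial scaling limit near the critical point, provided that the transition is continuous. We do not construct such a limit here. We prove the continuity of the transition, and we determine the behaviour of the VRJP at all weights above the critical one. Our results are the following.
\begin{itemize}
\item The VRJP and the ERRW are recurrent at their critical points, and their escape probabilities are continuous functions of the weight. This is the analogue, for these models, of the absence of percolation at $p_c$.
\item In the whole transient phase of the VRJP, the martingale $\psi$ of Sabot and Zeng has bounded moments of all positive and negative orders.
\item In the same phase, the VRJP satisfies an invariance principle, and its diffusion constant per jump tends to $0$ at the critical point. The density of states of $H_\beta$ has the same exponent at the bottom of the spectrum as that of the Laplacian.
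\item The critical point of the VRJP is the same on the half-space and on $\Z^d$. For $d\geq4$ it is also the limit of the critical points of slabs.
\end{itemize}

The starting observation is that a VRJP which has run for some time is again a VRJP, with larger weights. We prove a Rayleigh principle which says that larger weights make escape easier. Together, these facts show that the probability of staying trapped is submultiplicative. Transience, which is a qualitative property, then yields tail estimates with arbitrarily large exponents. These estimates are strong enough to survive a small decrease of the weights.

Let us now discuss earlier work. The closest is that of Berger, Legrand, Poudevigne and Sabot \cite{BLPS}. They obtained a moment of order $1+\varepsilon$ in the transient phase of the half-space, and all moments above the slab critical point when $d\geq4$. They conjectured the second and fourth statements above, as well as the recurrence of the critical VRJP. Rapenne \cite{Rap} proved uniform integrability of the martingale in the transient phase. The invariance principle for large weights is due to Sabot and Zeng \cite{SZ}. For trees, see \cite{Rap,PW}. Directed polymers have a similar martingale but behave differently, since weak disorder holds at their critical point \cite{JL}.

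Several ideas used below come from elsewhere. Our Rayleigh principle is a companion of Poudevigne's convex ordering \cite{Pou}. It concerns another observable, but the reduction to a single edge is his, as is the comparison of mean effective weights with electrical networks. In Section~\ref{sec:critical} we adapt the dimension count behind the equality of free and wired spanning forests on amenable graphs \cite{USF}, and we use a forbidden-interval argument of the kind familiar from the lace expansion. The Liouville property used in Section~\ref{sec:slab} was exploited for large weights by Gerard \cite{Ger}.

\section{Context and statement of the results}

\subsection{General notation}
Throughout, $d\geq3$ and $B_r=\{-r,\dots,r\}^d$. Graphs are connected and locally finite. Each edge $e$ has a fixed orientation $(e^-,e^+)$, and $\nabla_ef=f(e^+)-f(e^-)$. For a non-negative vector $\eta$, we put $|\eta|=\sum_x\eta_x$. We write $\tau_A$ for the hitting time of $A$, and $(X_n)_{n\geq0}$ for the skeleton of $Y$, that is, its sequence of successive positions.

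For $m>0$, the Inverse Gaussian law $IG(1,m)$ has density $\sqrt{m/(2\pi x^3)}\,e^{-m(x-1)^2/(2x)}$ on $(0,\infty)$. A variable $\xi$ with this law has moments of all real orders. For $t\geq0$ and $f\geq0$,
\begin{equation}\label{IG}
\E[\xi]=1,\qquad \E[\xi^2]=1+\frac1m,\qquad \E[e^{-t\xi}]=e^{m-\sqrt{m^2+2mt}},\qquad \E[\xi f(\xi)]=\E[f(1/\xi)].
\end{equation}

We call random weights \emph{admissible} if they are independent and each of them is either a positive constant or a Gamma variable with rate $1$. We denote by $\P_x$ the law of the VRJP started from $x$, averaged over the weights. On $\Z^d$ we consider two models, with a parameter $\lambda>0$:
\begin{itemize}
\item[(V)] $W_e=\lambda$ for every edge $e$;
\item[(E)] the $W_e$ are independent Gamma variables with shape $\lambda$ and rate $1$.
\end{itemize}
Their laws are written $\P^\lambda_x$. In model (E), $X$ is the ERRW with initial weights $\lambda$ \cite[Theorem 1]{ST}.

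For each model and each $\lambda$, either almost surely every vertex is visited infinitely often, or almost surely every vertex is visited finitely often \cite{SZ}. We say accordingly that $\lambda$ is recurrent or transient. By \cite[Theorems 2 and 3]{Pou}, each model has a critical point $\lambda_c\in(0,\infty)$: every $\lambda<\lambda_c$ is recurrent and every $\lambda>\lambda_c$ is transient.

\subsection{The random potential $\beta$}
Consider a graph with vertex set $V$ and weights $W$, and set $H_\beta(i,j)=2\beta_i\one\{i=j\}-W_{i,j}$. By \cite{STZ,LW,SZ}, there is a probability measure $\nu_V^W$ on potentials whose marginal on each finite set $U$ is
\begin{equation}\label{density}
\nu_U^{W,\zeta}(d\beta)=\one\{H>0\}\Big(\frac2\pi\Big)^{|U|/2}e^{-\frac12\langle\one,H\one\rangle-\frac12\langle\zeta,H^{-1}\zeta\rangle+\langle\zeta,\one\rangle}\frac{d\beta_U}{\sqrt{\det H}} .
\end{equation}
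Here $H=(H_\beta)_{U,U}$, the notation $H>0$ means positive definite, and $\zeta_x=\sum_{y\notin U}W_{x,y}$. When $W$ is random, $\beta$ is sampled conditionally on $W$.

For finite $U$, let $G_U=((H_\beta)_{U,U})^{-1}$, extended by $0$. If $U\neq V$, let $\psi_U=G_U\zeta$ on $U$ and $\psi_U=1$ outside $U$. The function $\psi_U$ is positive and $H_\beta\psi_U=0$ on $U$.

\begin{prop}[Theorem 1 and Proposition 3 in \cite{SZ}]\label{prop:SZ}
Let $V$ be infinite. Along an increasing exhaustion of $V$ by finite connected sets $U$, the matrix $G_U$ increases almost surely to a finite limit $\hat G$, and $\psi_U(x)$ is a martingale with limit $\psi(x)$. Almost surely, $\psi$ is positive everywhere or zero everywhere. If $\psi>0$ almost surely, the VRJP is almost surely transient. If $\psi=0$ almost surely, it is almost surely recurrent. In model {\rm(V)}, one of these two cases holds, and $(\beta,\psi)$ is stationary and ergodic.
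\end{prop}

For a positive function $\varphi$, let $P_x^\varphi$ be the law of the Markov process started from $x$ with jump rates $\frac12W_{i,j}\varphi(j)/\varphi(i)$. Its skeleton is the random walk with conductances $c_{i,j}=W_{i,j}\varphi(i)\varphi(j)$.

\subsection{The critical point}
Let $\theta(\lambda)=\P_0^\lambda(X_n\neq0\text{ for all }n\geq1)$.

\begin{thm}\label{thm:critical}
Let $d\geq3$. The VRJP and the ERRW on $\Z^d$ are almost surely recurrent at their critical points. In both models, $\theta$ is continuous on $(0,\infty)$.
\end{thm}

\subsection{The transient phase}
The four theorems of this subsection concern model (V).

\begin{thm}\label{thm:moments}
Let $\lambda>\lambda_c$. For every $p\in\R$,
$$\sup_{U\subset\Z^d\text{ finite}}\ \sup_{x\in\Z^d}\E[\psi_U(x)^p]<\infty .$$
In particular $\psi_{B_n}(0)$ converges in every $L^p$, $p\geq 1$, and $\psi(0)$ has moments of all real orders.
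\end{thm}

\begin{thm}\label{thm:diffusion}
Let $\lambda>\lambda_c$.
\begin{itemize}
\item[(i)] Under $\P_0^\lambda$, the law of $X$ is $\E[\psi(0)P_0^\psi(\cdot)]$. There is a constant $D(\lambda)>0$ such that, for almost every $\beta$, the law of $(X_{\lfloor nt\rfloor}/\sqrt n)_{t\geq0}$ under $P_0^\psi$ converges to that of a Brownian motion with covariance $D(\lambda)\,\mathrm{Id}$.
\item[(ii)] Under $\P_0^\lambda$, $(Y_{nt}/\sqrt n)_{t\geq0}$ converges in law to a non-degenerate Brownian motion.
\item[(iii)] $D(\lambda)\to0$ as $\lambda\downarrow\lambda_c$.
\end{itemize}
\end{thm}

The integrated density of states $N(E)$ is the limit, as $n\to\infty$, of the expected proportion of eigenvalues of $(H_\beta)_{B_n,B_n}$ which are at most $E$.

\begin{thm}\label{thm:dos}
For every $\lambda>\lambda_c$, $\displaystyle\lim_{E\downarrow0}\frac{\ln N(E)}{\ln E}=\frac d2$.
\end{thm}

\begin{rem}
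The continuous operator of \cite{RS} has $N(E)=\sqrt E/\pi$. On $\Z^d$, it is shown in \cite{DRRZ} that the exponent is $1/2$ for small $\lambda$, and at least $1$ for large $\lambda$.
\end{rem}

For a half-space or a slab $\Omega$, let $\lambda_c(\Omega)$ be the infimum of the constant weights for which the VRJP on $\Omega$ is almost surely transient.

\begin{thm}\label{thm:slab}
For $d\geq3$, $\lambda_c(\Z^{d-1}\times\Z_+)=\lambda_c$. For $d\geq4$, $\lambda_c(\Z^{d-1}\times\{-n,\dots,n\})\to\lambda_c$ as $n\to\infty$.
\end{thm}

\begin{rem}
Theorems \ref{thm:moments} and \ref{thm:slab} prove Conjectures 2.5 and 2.4 of \cite{BLPS}. We do not prove the exponential localization expected there for all $\lambda<\lambda_c$. Nor do we prove that the covariance in Theorem \ref{thm:diffusion}(ii) vanishes at $\lambda_c$.
\end{rem}

\subsection{The capacity inequality}
Let $U\subsetneq V$ be finite and let $\eta\geq0$ be supported in $U$. We define
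$$\capa_U(\eta)=\sum_x\eta_x\,\E_x\Big[\exp\Big(-\int_0^{\tau_{U^c}}\eta_{Y_s}\,ds\Big)\Big].$$
All the theorems above rest on the following estimate.

\begin{prop}\label{prop:key}
On any graph with admissible weights, for every $t\geq1$,
$$\E\big[e^{-t\langle\eta,\psi_U\rangle}\big]\leq t^{-\capa_U(\eta)} .$$
\end{prop}

\subsection{Organisation of the paper}
\begin{itemize}
\item Section \ref{sec:background} collects the known facts on $\beta$ that we need.
\item Section \ref{sec:lemmas} contains the Rayleigh principle and three other lemmas. Section \ref{sec:key} deduces Proposition \ref{prop:key}.
\item Theorem \ref{thm:moments} is proved in Section \ref{sec:moments}, and Theorem \ref{thm:critical} in Section \ref{sec:critical}.
\item The last two sections prove Theorems \ref{thm:diffusion}, \ref{thm:dos} and \ref{thm:slab}.
\end{itemize}

\section{Background on the $\beta$-potential}\label{sec:background}

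In this section $V$ is finite and $W$ is deterministic. Diagonal entries of $W$ only translate $\beta$ and do not affect the law of $H_\beta$.

\begin{prop}[\cite{STZ,LW} and Lemma 5 in \cite{SZ}]\label{prop:cond}
Let $\beta\sim\nu_V^W$.
\begin{itemize}
\item[(i)] If $m=\sum_{j\neq i}W_{i,j}$, then $m/(2\beta_i-W_{i,i})\sim IG(1,m)$. The restrictions of $\beta$ to two disjoint non-adjacent sets are independent.
\item[(ii)] Let $S=V\setminus U$. Conditionally on $\beta_U$, the law of $\beta_S$ is $\nu_S^{\check W}$, where
$$\check W=W_{S,S}+W_{S,U}G_UW_{U,S}.$$
\end{itemize}
\end{prop}

We call $\check W$ the effective weights on $S$, obtained by \emph{eliminating} $U$. The matrix $2\beta_S-\check W$ is a Schur complement of $H_\beta$, so vertices can be eliminated in several stages. When $S=\{a,b\}$ we write $w(a,b)=\check W_{a,b}$.

Merging $U^c$ into a single vertex $\delta$, and adding the weights of parallel edges, changes neither the law of $(\beta_U,\psi_U)$ nor the VRJP before $\tau_{U^c}$. Let $x\in U$ and let $w=w(x,\delta)\geq\zeta_x$ in the merged graph. Eliminating $U\setminus\{x\}$ gives $G_U(x,x)=1/(2\beta_x-\check W_{x,x})$ and
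\begin{equation}\label{MY}
\psi_U(x)=w\,G_U(x,x)\sim IG(1,w)\quad\text{conditionally on }w .
\end{equation}
This is the discrete Matsumoto--Yor property of \cite{Rap,RS}. By \eqref{IG},
\begin{equation}\label{sym}
\E[\psi_U(x)]=1,\qquad \E[\psi_U(x)f(\psi_U(x))]=\E[f(1/\psi_U(x))].
\end{equation}

\begin{prop}[Theorem 2 in \cite{ST} and Theorem 3 in \cite{STZ}]\label{prop:mixture}
In the time scale $\sum_i(L_i^2-1)$, the VRJP started from $x$ has law $\E[P_x^{\varphi}(\cdot)]$ with $\varphi=G_V(x,\cdot)$. If $Q_x$ denotes the law of this function up to a multiplicative constant, then $dQ_x/dQ_y=\varphi(x)/\varphi(y)$.
\end{prop}

The last assertion is read off the explicit density in \cite{ST}. In the merged graph, $\psi_U$ is proportional to $G_V(\delta,\cdot)$. Hence, for $x\in U$ and any event $F$ concerning the time-changed process up to its exit from $U$,
\begin{equation}\label{tilt}
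\P_x(F)=\E\big[\psi_U(x)P_x^{\psi_U}(F)\big].
\end{equation}
The event may involve the exit point, which on both sides is chosen proportionally to the weights.

Finally, let $\varphi>0$ satisfy $H_\beta\varphi=0$ on $U$, and let $c_{i,j}=W_{i,j}\varphi(i)\varphi(j)$. For $f$ supported in $U$, and for $y\in U$ and $z\sim y$,
\begin{equation}\label{ground}
\langle\varphi f,H_\beta\varphi f\rangle=\sum_ec_e(\nabla_ef)^2,\qquad \varphi(y)\geq\frac{W_{y,z}}{2\beta_y}\varphi(z).
\end{equation}
Thus the network $c$ killed outside $U$ has Green function $G_U(x,y)/(\varphi(x)\varphi(y))$. At $y\in U$, its total conductance is $c(y)=2\beta_y\varphi(y)^2$, and the total jump rate under $P^\varphi_x$ is $\beta_y$. By merging $U^c$, formulas \eqref{MY}--\eqref{ground} also hold for finite subsets of infinite graphs.

\section{Preliminary lemmas}\label{sec:lemmas}

In the first two lemmas, the graph is finite and the weights are deterministic.

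\begin{lem}\label{lem:hit}
\begin{itemize}
\item[(i)] For $S=V\setminus U$ and distinct $a,b\in S$,
$$\E[\check W_{a,b}]=W_{a,b}+\sum_{x\in U}W_{a,x}\,\P_x(Y_{\tau_S}=b).$$
\item[(ii)] For distinct $a,b\in V$ and $\ell\geq1$, $\ \P_a(L_a(\tau_b)>\ell)=\E[e^{-(\ell-1)w(a,b)}]$.
\end{itemize}
\end{lem}

\begin{proof}
If $\varphi>0$ and $H_\beta\varphi=0$ on $U$, then for $x\in U$,
\begin{equation}\label{exit}
\varphi(x)P_x^\varphi(\text{enter $S$ at }b)=\varphi(b)\,(G_UW_{U,b})(x).
\end{equation}
Indeed both sides solve $H_\beta u=0$ on $U$ with boundary values $\varphi(b)\one_b$. Taking $\varphi=\psi_U$ and using \eqref{tilt} gives (i).

For (ii), take $S=\{a,b\}$, $w=w(a,b)$ and $\varphi=G_V(a,\cdot)$. Then $\xi=\varphi(b)/\varphi(a)$ equals $\psi_{V\setminus\{a\}}(b)$, so it has law $IG(1,w)$ given $w$. Under $P_a^\varphi$, the time spent at $a$ before hitting $b$ is exponential, and by \eqref{exit} its rate is
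$$\frac12\sum_xW_{a,x}\frac{\varphi(x)}{\varphi(a)}P_x^\varphi(\tau_b<\tau_a)=\frac{w\xi}2 .$$
By Proposition \ref{prop:mixture} this time is $L_a(\tau_b)^2-1$. We conclude with \eqref{IG}, which gives
\begin{equation}\label{laplace}
\E\big[e^{-w\xi(\ell^2-1)/2}\,\big|\,w\big]=e^{-(\ell-1)w}.
\end{equation}
\end{proof}

Let $\mathcal C_W(a,b)=\E[w(a,b)]$. By Lemma \ref{lem:hit}(i), it plays the role of an effective conductance for the VRJP.

\begin{lem}[Rayleigh principle]\label{lem:rayleigh}
$\mathcal C_W(a,b)$ is a non-decreasing function of each weight.
\end{lem}

\begin{proof}
Fix an edge $\{j,k\}$ and eliminate the complement of $S=\{a,b\}\cup\{j,k\}$. By \eqref{density}, the law of the eliminated potentials does not involve $W_{j,k}$. This weight enters $\check W$ only as an additive term in $\check W_{j,k}$. Since $\mathcal C_W(a,b)=\E[\mathcal C_{\check W}(a,b)]$, we may assume that $V=S$.

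The case $|V|=2$ is clear. If $V=\{a,i,b\}$, Proposition \ref{prop:cond}(i) gives
\begin{equation}\label{three}
\mathcal C_W(a,b)=W_{a,b}+\frac{W_{a,i}W_{i,b}}{W_{a,i}+W_{i,b}},
\end{equation}
which is non-decreasing in each weight.

Now let $|V|=4$, $U=\{j,k\}$ and $v=W_{j,k}$. For $i\in U$, write $W_{a,i}=p_i\zeta_i$ and $W_{i,b}=(1-p_i)\zeta_i$ with $p_i\in[0,1]$. By symmetry of $G_U$,
\begin{align*}
w(a,b)-W_{a,b}&=\sum_{i,l\in U}\zeta_i\zeta_lG_U(i,l)\,p_i(1-p_l)\\
&=\sum_{i\in U}\zeta_ip_i(1-p_i)\psi_U(i)+(p_j-p_k)^2\zeta_j\zeta_kG_U(j,k).
\end{align*}
The expectation of the sum on the last line does not depend on $v$, by \eqref{sym}. It remains to treat $\E[\zeta_j\zeta_kG_U(j,k)]$, when $\zeta_j\zeta_k>0$.

The law of $G_U$ depends only on $(\zeta_j,v,\zeta_k)$. So this expectation is $\mathcal C(a,b)$ for the path $a,j,k,b$ with weights $\zeta_j,v,\zeta_k$. On this path, eliminating $j$ produces a weight $A=\zeta_jv/(2\beta_j)$ between $a$ and $k$. By \eqref{IG},
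$$\E[e^{-tA}]=\exp\Big(\zeta_j+v-\sqrt{(\zeta_j+v)^2+2t\zeta_jv}\Big).$$
The derivative of the exponent in $v$ is non-positive, because $(\zeta_j+v+t\zeta_j)^2\geq(\zeta_j+v)^2+2t\zeta_jv$. By \eqref{three}, the quantity we are studying equals
$$\E\Big[\frac{A\zeta_k}{A+\zeta_k}\Big]=\zeta_k^2\int_0^\infty\big(1-\E[e^{-tA}]\big)e^{-t\zeta_k}\,dt ,$$
which is therefore non-decreasing in $v$.
\end{proof}

The two computations in the next lemma are standard; see \cite{ST,STZ}.

\begin{lem}\label{lem:restart}
Consider a finite graph with admissible weights and a finite stopping time $\sigma$ of $Y$. Let $W'_{i,j}=W_{i,j}L_i(\sigma)L_j(\sigma)$.
\begin{itemize}
\item[(i)] Given $W$ and $(Y_s)_{s\leq\sigma}$, the process after $\sigma$ is a time change of the VRJP with weights $W'$, whose local times are $L_i'=L_i/L_i(\sigma)$.
\item[(ii)] Given only $(Y_s)_{s\leq\sigma}$, the $W'_e$ are independent. If $W_e$ is Gamma with shape $a_e$ and $e$ has been crossed $n_e$ times, then $W'_e$ is Gamma with shape $a_e+n_e$ and rate $1$. In particular, the conditional law of $W'$ stochastically dominates the initial law of $W$.
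\end{itemize}
\end{lem}

\begin{proof}
At $i$, the intensity of jumps to $j$ is $W_{i,j}L_j\,dL_i=W'_{i,j}L'_j\,dL'_i$. This proves (i), with the clock $\sum_i(L_i'-1)$. The integrated jump rate across $\{i,j\}$, in both directions, is $W_{i,j}(L_iL_j-1)$. So the likelihood of a path is
\begin{equation}\label{likelihood}
\prod_{e=\{i,j\}}W_e^{n_e}e^{-W_e(L_iL_j-1)}
\end{equation}
times a factor which does not depend on $W$. By Bayes' formula the weights remain independent, and a Gamma weight gets shape $a_e+n_e$ and rate $L_iL_j$. A constant weight is multiplied by $L_iL_j\geq1$. This proves (ii).
\end{proof}

\begin{lem}\label{lem:continuity}
In models {\rm(V)} and {\rm(E)}, $Y$ does not explode. For fixed $T$ and $R$, the laws of $Y$ stopped at time $T$ and of $Y$ stopped at $\tau_{B_R^c}$ are continuous in $\lambda$ for the total variation distance.
\end{lem}

\begin{proof}
In model (V) the total jump rate at time $s$ is at most $2d\lambda(1+s)$. In model (E), by \eqref{likelihood}, the rate from $i$ across $e$ given the past is $(\lambda+n_e)/L_i$, so the total rate after $n$ jumps is at most $2d\lambda+n$. Hence there is no explosion. The expectation of \eqref{likelihood} is continuous in $\lambda$, and Scheff\'e's lemma gives the claim for time $T$. The other claim follows because $\tau_{B_R^c}$ is almost surely finite.
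\end{proof}

\section{Proof of the capacity inequality}\label{sec:key}

\begin{proof}[Proof of Proposition \ref{prop:key}]
We may assume that $\eta\neq0$. Merge $U^c$ into a vertex $\delta$; the weights remain admissible. For $\varepsilon\in(0,1]$, add a vertex $a$, joined to each $x$ in the support of $\eta$ by an edge of weight $\varepsilon\eta_x$. Call $W^\varepsilon$ the resulting weights. When $\varepsilon=1$, and as long as $a$ has not been visited, the VRJP jumps to $a$ at rate $\eta_{Y_s}$. Therefore Lemma \ref{lem:hit}(i) gives
\begin{equation}\label{capC}
\E[\mathcal C_{W^1}(a,\delta)]=\capa_U(\eta).
\end{equation}

Now fix $\varepsilon<1$ and run the VRJP with weights $W^\varepsilon$ from $a$. By Lemma \ref{lem:hit}(ii),
$$Z(\ell):=\P_a(L_a(\tau_\delta)>\ell)=\E[e^{-(\ell-1)w(a,\delta)}].$$
This function is positive and smooth on $(1,\infty)$. Let $\sigma$ be the minimum of $\tau_\delta$ and $\inf\{s:L_a(s)>\ell\}$, and let $W'$ be the weights of Lemma \ref{lem:restart}. The event $\{\sigma<\tau_\delta\}$ has probability $Z(\ell)$. On this event, $Y_\sigma=a$ and $L_a(\sigma)=\ell$. So for $r>1$,
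$$Z(\ell)-Z(r\ell)=\E_a\big[\one\{\sigma<\tau_\delta\}\big(1-e^{-(r-1)w'}\big)\big],$$
where, given $W$ and the path up to $\sigma$, $w'$ has the law of $w(a,\delta)$ for the weights $W'$. Divide by $r-1$ and let $r\downarrow1$. By monotone convergence,
$$-\ell Z'(\ell)=\E_a\big[\one\{\sigma<\tau_\delta\}\,\mathcal C_{W'}(a,\delta)\big].$$

Suppose that $\ell\geq1/\varepsilon$. On $\{\sigma<\tau_\delta\}$ we have $W'_{a,x}\geq\varepsilon\ell\eta_x\geq\eta_x$. By Lemma \ref{lem:restart}(ii), the law of $W'$ given the path then dominates the law of $W^1$. Lemma \ref{lem:rayleigh} and \eqref{capC} yield
$$-\ell Z'(\ell)\geq\capa_U(\eta)\,Z(\ell).$$
Integrating from $1/\varepsilon$ to $t/\varepsilon$, we get $Z(t/\varepsilon)\leq t^{-\capa_U(\eta)}$. Since $w(a,\delta)=\varepsilon\langle\eta,G_U\zeta\rangle$ with $\zeta=W_{U,\delta}$, this reads
$$\E\Big[\int e^{-(t-\varepsilon)\langle\eta,G_U\zeta\rangle}\,\nu_U^{W,\zeta+\varepsilon\eta}(d\beta)\Big]\leq t^{-\capa_U(\eta)} .$$
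The density \eqref{density} converges pointwise as $\varepsilon\to0$, and Fatou's lemma concludes the proof.
\end{proof}

\section{Moments in the transient phase}\label{sec:moments}

For $h>0$, let $T_h$ be an independent exponential time of rate $h$, and let $T_0=\infty$. For finitely supported $\eta\geq0$ on $\Z^d$, define
$$\capa_h^\lambda(\eta)=\sum_x\eta_x\,\E_x^\lambda\Big[\exp\Big(-\int_0^{T_h}\eta_{Y_s}\,ds\Big)\Big].$$
This quantity is continuous and non-decreasing in $h\in[0,\infty)$. It is unchanged if $\eta$ is replaced by a translate $\eta^x=\eta_{\cdot-x}$. For every finite $U$ containing the support of $\eta$, we have $\capa^\lambda_U(\eta)\geq\capa_0^\lambda(\eta)$.

\begin{lem}\label{lem:large}
In models {\rm(V)} and {\rm(E)}, if $\lambda$ is transient, then $\sup_\eta\capa_0^\lambda(\eta)=\infty$.
\end{lem}

\begin{proof}
By transience, $\alpha=\capa_0^\lambda(\one_0)>0$. By \eqref{sym} and Proposition \ref{prop:key}, for $U\ni0$ and $t\geq1$,
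$$\E[\psi_U(0);\psi_U(0)>t]=\P(\psi_U(0)<1/t)\leq e\,t^{-\alpha}.$$
So the variables $\psi_U(0)$ are uniformly integrable.

Next, $\hat G(0,x)\to0$ in probability as $x\to\infty$. To see this, take $\Lambda=B_R\cup(x+B_R)$ with $|x|_\infty>2R+1$. Then $G_\Lambda$ is block diagonal. The kernel $\hat G-G_\Lambda$ is positive semi-definite, since $\langle\mu,G_U\mu\rangle$ is the supremum of $2\langle\mu,f\rangle-\langle f,H_\beta f\rangle$ over $f$ supported in $U$. Hence
$$\hat G(0,x)^2\leq(\hat G-G_{B_R})(0,0)\cdot(\hat G-G_{x+B_R})(x,x).$$
The two factors have the same law, and the first tends to $0$ as $R\to\infty$.

Let $0,x\in U$. By \eqref{ground} and the bound $G_U(x,x)\geq1/(2\beta_x)$,
$$\psi_U(0)P_0^{\psi_U}(\tau_x<\tau_{U^c})=\frac{G_U(0,x)\psi_U(x)}{G_U(x,x)}\leq\min\big(\psi_U(0),\,2\beta_x\psi_U(x)\hat G(0,x)\big).$$
The variables $\beta_x\psi_U(x)$ are tight. So the expectation of the right-hand side tends to $0$ as $x\to\infty$, uniformly in $U$. By \eqref{tilt}, $\P_0^\lambda(\tau_x<\infty)\to0$. Consequently, if $A$ consists of $k$ points which are far enough from each other, then $\capa_0^\lambda(\one_A)\geq k\alpha/2$.
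\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
Let $p>0$. Choose $\eta$, supported in some $B_r$, with $\capa_0^\lambda(\eta)>2p$. Set
$$\Pi_x=\prod_{y\in x+B_r}\min\big(1,\lambda/(2\beta_y)\big).$$
By Proposition \ref{prop:cond}(i), $1/\Pi_x$ has moments of all orders.

If $x+B_r\not\subset U$, apply the inequality in \eqref{ground} along a self-avoiding path in $x+B_r$ from $x$ until it leaves $U$. This gives $\psi_U(x)\geq\Pi_x$. If $x+B_r\subset U$, the same argument gives $\psi_U(x)\geq\Pi_x\psi_U(y)$ for every $y\in x+B_r$. Hence
\begin{equation}\label{compare}
\psi_U(x)\geq\Pi_x\,\langle\eta^x,\psi_U\rangle/|\eta| .
\end{equation}
For $q>0$,
\begin{equation}\label{mellin}
\E\big[\langle\eta^x,\psi_U\rangle^{-q}\big]=\frac1{\Gamma(q)}\int_0^\infty t^{q-1}\,\E\big[e^{-t\langle\eta^x,\psi_U\rangle}\big]dt .
\end{equation}
For $q=2p$, Proposition \ref{prop:key} bounds this uniformly in $U$ and $x$. By the Cauchy--Schwarz inequality, $\E[\psi_U(x)^{-p}]$ is uniformly bounded. By \eqref{sym}, it is equal to $\E[\psi_U(x)^{p+1}]$.
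\end{proof}

\section{Recurrence at the critical point}\label{sec:critical}

In this section we treat models (V) and (E) together.

\medskip\noindent\textbf{Strategy of the proof:} We show that the set of transient parameters is open. If $\capa_h^\lambda(\eta)\geq5$, Proposition \ref{prop:key} gives lower bounds on the conductances of the environment. Since $d\geq3$, these bounds imply that the process rarely comes back from far away. The capacity is then close to a finite-volume quantity, which is continuous in $\lambda$. Near a transient parameter, this forbids the values in $[5,6)$. So the capacity cannot fall below $6$ as $h$ decreases to $0$.

\subsection{A stationary environment for the killed process}

\begin{lem}\label{lem:env}
For $\lambda,h>0$, there is a stationary field $(W,\beta,\varphi)$ on $\Z^d$, with $\varphi>0$ and $H_\beta\varphi=h$, which has the following properties.
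\begin{itemize}
\item[(i)] $W$ has the law of the model, the range of dependence of $(W,\beta)$ is bounded independently of $(\lambda,h)$, and $\E[2\beta_x]=1+h+2d\lambda$.
\item[(ii)] $\varphi(x)$ satisfies \eqref{sym}.
\item[(iii)] $\E[e^{-t\langle\eta,\varphi\rangle}]\leq t^{-\capa_h^\lambda(\eta)}$ for every $t\geq1$ and every finitely supported $\eta\geq0$.
\item[(iv)] Let $P_x^c$ be the law of the walk with conductances $c_{y,z}=W_{y,z}\varphi(y)\varphi(z)$ and $c_{y,\delta}=h\varphi(y)$, killed at $\delta$. Under $\P^\lambda_x$, the skeleton of $(Y_s)_{s<T_h}$ has law $\E[\varphi(x)P_x^c(\cdot)]$.
\end{itemize}
\end{lem}

\begin{proof}
Let $U$ be the torus of side $M$, and join each of its vertices to a vertex $\delta$ with weight $h$. Before $\tau_\delta$, the VRJP on this graph is the VRJP on the torus run up to time $T_h$. By \eqref{MY} with $w\geq h$,
$$\E[\psi_U(x)^{-1}]=\E[\psi_U(x)^2]\leq1+1/h .$$
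So the periodic extensions of $(W,\beta,\psi_U)$ converge in law, along a subsequence $M\to\infty$, to a stationary field $(W,\beta,\varphi)$ with $\varphi>0$ and $H_\beta\varphi=h$.

Point (i) follows from \eqref{density} and Proposition \ref{prop:cond}(i). Point (ii) passes to the limit thanks to the $L^2$ bound. The processes on the torus and on $\Z^d$ agree until they leave $B_{\lfloor M/3\rfloor}$, and there is no explosion. Hence $\capa_U(\eta)\to\capa_h^\lambda(\eta)$, and Proposition \ref{prop:key} gives (iii). By \eqref{tilt} and the $L^2$ bound, the two probability measures in (iv) give the same mass to each finite path. These masses sum to $1$, so the measures coincide.
\end{proof}

\subsection{Returns from far away}

For $R\geq r$, let $\mathcal R(r,R,h)$ be the event that $Y$ leaves $B_R$ and afterwards visits $B_r$ before time $T_h$. It decreases with $R$.

\begin{prop}\label{prop:local}
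Let $I\subset(0,\infty)$ be compact, let $\eta\geq0$ be supported in $B_r$, and let $\varepsilon>0$. There is $R$ such that, for all $(\lambda,h)\in I\times(0,1]$ with $\capa_h^\lambda(\eta)\geq5$,
$$\max_{x\in B_r}\P_x^\lambda(\mathcal R(r,R,h))\leq\varepsilon .$$
\end{prop}

\begin{proof}
We use the environment of Lemma \ref{lem:env}. All constants, limits and tightness statements below are uniform over the pairs $(\lambda,h)$ of the statement. Let
$$\mathcal E(f)=\sum_ec_e(\nabla_ef)^2+h\sum_x\varphi(x)f(x)^2=\langle\varphi f,H_\beta\varphi f\rangle ,$$
where $e$ runs over the edges of $\Z^d$. Let $g_\Lambda$ be the Green function of the network killed at $\delta$ and outside a finite set $\Lambda$. Thus
\begin{equation}\label{var}
\langle\mu,g_\Lambda\mu\rangle=\sup\{2\langle\mu,f\rangle-\mathcal E(f):\ f\text{ supported in }\Lambda\}.
\end{equation}
As $\Lambda\uparrow\Z^d$, $g_\Lambda$ increases to a limit $g$, which is finite because $h>0$. Put $k_\Lambda=g-g_\Lambda$. By \eqref{var}, $\|\mu\|_\Lambda=\langle\mu,k_\Lambda\mu\rangle^{1/2}$ is a seminorm, it decreases with $\Lambda$, and $\|\mu\|_\Lambda^2\leq\langle\mu,g\mu\rangle$. We write $\|e\|_\Lambda=\|\one_{e^+}-\one_{e^-}\|_\Lambda$.

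\medskip\noindent\textbf{Step 1: Lower bounds on the conductances.}
By Lemma \ref{lem:env}(iii) and the formula \eqref{mellin}, $\E[\langle\eta^x,\varphi\rangle^{-4}]\leq1$. For $K\geq1$, call a vertex $x$ good if $2\beta_y\leq K$ and $W_{y,z}\geq1/K$ for all $y\in x+B_r$ and $z\sim y$. Call an edge good if both its ends are good. By Lemma \ref{lem:env}(i), the good edges form a finitely dependent percolation whose density tends to $1$ as $K\to\infty$.

The inequality in \eqref{ground} holds for $\varphi$, since $H_\beta\varphi\geq0$. At a good vertex it gives $\varphi(x)\geq K^{-2dr}\langle\eta^x,\varphi\rangle/|\eta|$. Therefore
\begin{equation}\label{good}
\E[\varphi(x)^{-4};\,x\text{ good}]\leq C_K,\qquad\E[c_e^{-2};\,e\text{ good}]\leq C_K .
\end{equation}
In particular $1/\varphi(x)$ and $1/c_e$ are tight. By Lemma \ref{lem:env}(ii), $\varphi(x)$ is then uniformly integrable.

\medskip\noindent\textbf{Step 2: A probability measure of small energy.}
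Fix a supercritical parameter $p<1$ for bond percolation on $\Z^d$. A finitely dependent percolation of high enough density dominates Bernoulli percolation with parameter $p$ \cite{LSS}. So we can fix $K$, and enlarge the probability space, in such a way that all open edges of this Bernoulli percolation are good. Let $\mathcal K$ be its infinite cluster. We use the following standard fact \cite[Chapter 7]{Gri}: with probability at least $1-Ce^{-n/C}$, $\mathcal K$ meets $B_n$ and any two points of $\mathcal K\cap B_{2n}$ are joined by an open path in $B_{4n}$.

Let $x^*$ be a point of $\mathcal K$ closest to $x$ in the supremum norm. By the Borel--Cantelli lemma, $x\mapsto x^*$ is almost surely finite-to-one. For each edge $e$, choose a self-avoiding open path $\gamma_e$ from $(e^-)^*$ to $(e^+)^*$ inside the smallest possible box centred at $e^-$. Then
\begin{equation}\label{reroute}
\P(e'\in\gamma_e)\leq C\exp(-\mathrm{dist}(e,e')/C).
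\end{equation}

Let $\rho_m$ be the uniform probability on $B_m$, and let $\mu_m$ be its image under $x\mapsto x^*$. Let $J=\nabla(-\Delta)^{-1}\rho_m$, where $\Delta$ is the Laplacian of $\Z^d$. Since $d\geq3$, $\sum_eJ_e^2\leq Cm^{2-d}$. For finitely supported $f$, put $f^*(x)=f(x^*)$. Then
$$\langle\mu_m,f\rangle=\sum_eJ_e\nabla_ef^*\leq\sum_{e'}\Theta_{e'}|\nabla_{e'}f|,\qquad\text{where }\Theta_{e'}=\sum_e|J_e|\,\one\{e'\in\gamma_e\}.$$
By the Cauchy--Schwarz inequality and \eqref{var}, $\langle\mu_m,g\mu_m\rangle\leq\sum_{e'}\Theta_{e'}^2/c_{e'}$. Only good edges contribute to this sum. By \eqref{good}, then by Minkowski's and Young's inequalities together with \eqref{reroute},
\begin{equation}\label{thomson}
\E\langle\mu_m,g\mu_m\rangle\leq C\sum_{e'}\E[\Theta_{e'}^4]^{1/2}\leq C'\sum_eJ_e^2\leq C''m^{2-d}.
\end{equation}

\medskip\noindent\textbf{Step 3: The gradients of $k_\Lambda$ are small.}
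Let $\Lambda=B_n$. For $x,y\in\Lambda$, the Markov property gives
$$k_\Lambda(x,y)=\sum_zP_x^c(\text{leave $\Lambda$ at }z)\,g(z,y),$$
where $z$ runs over the $2d(2n+1)^{d-1}$ lattice neighbours of $\Lambda$. This number therefore bounds the rank of $k_\Lambda$ on $\Lambda\times\Lambda$.

Let $A$ be the matrix which maps $f\in\R^\Lambda$ to $(\sqrt{c_e}\,\nabla_ef)_{e\subset\Lambda}$. For every vector $u$ and every finitely supported $f$,
$$2\langle A^Tu,f\rangle-\mathcal E(f)\leq2\langle u,Af_\Lambda\rangle-\langle Af_\Lambda,Af_\Lambda\rangle\leq\langle u,u\rangle .$$
By \eqref{var}, $0\leq Ak_\Lambda A^T\leq AgA^T\leq\mathrm{Id}$. So the trace of $Ak_\Lambda A^T$ is at most its rank:
$$\sum_{e\subset B_n}c_e\|e\|_{B_n}^2\leq2d(2n+1)^{d-1}.$$

Fix $e\subset B_n$. It has $2n(2n+1)^{d-1}$ translates $e+v\subset B_n$, and each of them satisfies $B_n-v\subset B_{3n}$. By monotonicity and stationarity, $\E[c_e\|e\|_{B_{3n}}^2]\leq\E[c_{e+v}\|e+v\|_{B_n}^2]$. Averaging over $v$ gives
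$$\E\big[c_e\|e\|_{B_{3n}}^2\big]\leq d/n .$$
Since $1/c_e$ is tight, $\|e\|_{B_R}\to0$ in probability as $R\to\infty$, for each fixed edge $e$.

\medskip\noindent\textbf{Step 4: Conclusion.}
Let $x\in B_r$ and $m\geq r$. If $\mathcal K$ meets $B_m$, then $\mu_m$ is a probability measure on $B_{3m}$, and the triangle inequality gives
$$\|\one_x\|_{B_R}\leq\langle\mu_m,g\mu_m\rangle^{1/2}+\sum_{e\subset B_{3m}}\|e\|_{B_R}.$$
Let $R\to\infty$ and then $m\to\infty$. By Step 3 and \eqref{thomson}, $\|\one_x\|_{B_R}\to0$ in probability. Hence $k_{B_R}(x,y)\to0$ in probability for all $x,y\in B_r$.

Under $P_x^c$, the expected number of visits to $y$ after leaving $B_R$ is $k_{B_R}(x,y)c(y)$, where $c(y)=2\beta_y\varphi(y)^2$ is tight. By Lemma \ref{lem:env}(iv),
\begin{equation}\label{return}
\P_x^\lambda(\mathcal R(r,R,h))\leq\E\Big[\varphi(x)\min\Big(1,\sum_{y\in B_r}k_{B_R}(x,y)c(y)\Big)\Big].
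\end{equation}
The right-hand side tends to $0$, because $\varphi(x)$ is uniformly integrable.
\end{proof}

\subsection{The transient phase is open}

\begin{proof}[Proof of Theorem \ref{thm:critical}]
Let $\lambda_0$ be transient. By Lemma \ref{lem:large}, choose $\eta$, supported in some $B_r$, with $\capa_0^{\lambda_0}(\eta)\geq8$. Let $R$ be given by Proposition \ref{prop:local} for $I=[\lambda_0/2,2\lambda_0]$ and $\varepsilon=1/|\eta|\leq1/8$. By Lemma \ref{lem:continuity}, there is a neighbourhood $I_0\subset I$ of $\lambda_0$ on which
$$\capa_{B_R}^\lambda(\eta)\geq7\quad\text{and}\quad\capa_1^\lambda(\eta)\geq7 .$$

Let $\lambda\in I_0$ and $h\in(0,1]$. Outside $\mathcal R(r,R,h)$, the integral of $\eta_{Y_s}$ up to $T_h$ is at most its integral up to $\tau_{B_R^c}$. Therefore
$$\capa_h^\lambda(\eta)\geq5\quad\Longrightarrow\quad\capa_h^\lambda(\eta)\geq\capa_{B_R}^\lambda(\eta)-\varepsilon|\eta|\geq6 .$$
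The continuous function $h\mapsto\capa_h^\lambda(\eta)$ thus avoids $[5,6)$ on $(0,1]$, and it is at least $7$ at $h=1$. So it is at least $6$ on all of $(0,1]$. Proposition \ref{prop:local} now applies to every $h\in(0,1]$. Letting $h\to0$, we get $\P_0^\lambda(\mathcal R(r,R,0))\leq1/8$. Hence $\lambda$ is not recurrent, and so it is transient.

The set of transient parameters is therefore open. It contains no $\lambda<\lambda_c$, so it does not contain $\lambda_c$.

It remains to prove the continuity of $\theta$. Let $\theta_R(\lambda)$ be the probability of leaving $B_R$ before returning to $0$. It is continuous in $\lambda$ and decreases to $\theta(\lambda)$ as $R\to\infty$. So $\theta$ is upper semi-continuous, and hence continuous at every recurrent parameter, where it vanishes. Near a transient $\lambda_0$, Proposition \ref{prop:local} applies on $I_0\times(0,1]$ with arbitrary $\varepsilon$. It shows that $\theta_R\to\theta$ uniformly on $I_0$.
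\end{proof}

\section{Diffusion and density of states}

\begin{proof}[Proof of Theorem \ref{thm:diffusion}]
\textbf{Step 1: Proof of (i).}
By Theorem \ref{thm:moments} we can let $U=B_n\uparrow\Z^d$ in \eqref{tilt}, for events depending on finitely many jumps. So the time-changed VRJP has law $\E[\psi(0)P_0^\psi(\cdot)]$. The conductances $c_{x,y}=\lambda\psi(x)\psi(y)$ are stationary and ergodic, and have moments of all real orders.

By \cite[Theorem 1.3]{ADS1}, the continuous-time walk among stationary ergodic conductances satisfies a quenched invariance principle, with deterministic non-degenerate covariance, as soon as $\E[c_e^p]$ and $\E[c_e^{-q}]$ are finite for some $p,q>1$ with $1/p+1/q<2/d$. The ergodic theorem transfers this to the skeleton. The covariance is scalar because the law of $\psi$ is invariant under the symmetries of the lattice.

\medskip\noindent\textbf{Step 2: Proof of (ii).}
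Let $\bar c=\E[c(0)]$, with $c(0)=2\beta_0\psi(0)^2$. The measure $\mathbb Q=\E[c(0)P_0^\psi(\cdot)]/\bar c$ is equivalent to $\E[\psi(0)P_0^\psi(\cdot)]$. Under $\mathbb Q$, the sequence of environments seen from the walker, steps and holding times is stationary and ergodic.

Let $\ell_x(n)$ be the time spent at $x$ by the Markov process before its $n$-th jump. The $n$-th jump of $Y$ occurs at time
$$s_n=\sum_x\big(\sqrt{1+\ell_x(n)}-1\big).$$
This sequence is subadditive. Let $\chi$ be the first holding time, which is $\mathbb Q$-integrable, and let $\ell=\ell_0(\infty)$. By Kingman's theorem, $s_n/n$ converges almost surely to $\lim\E_{\mathbb Q}[s_n]/n$. Removing the first step of the path and using stationarity, we see that this limit is
$$\kappa=\lim_n\E_{\mathbb Q}[s_{n+1}-s_n]=\E_{\mathbb Q}\big[\sqrt{1+\ell}-\sqrt{1+\ell-\chi}\big].$$

Put $w=\psi(0)/\hat G(0,0)$. By passing to the limit in \eqref{MY}, $\psi(0)\sim IG(1,w)$ given $w$. By \eqref{ground}, the quenched probability of never returning to $0$ is $q=\psi(0)w/c(0)$, and $\ell$ is exponential with rate $q\beta_0=w/(2\psi(0))$. Moreover $\ell-\chi$ is zero with probability $q$, and otherwise has the law of $\ell$. By the last identity in \eqref{IG} and by \eqref{laplace},
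$$\kappa\,\bar c=\E\Big[\psi(0)\,w\int_1^\infty e^{-w(u^2-1)/(2\psi(0))}du\Big]=\E\Big[w\int_1^\infty e^{-(u-1)w}du\Big]=1 .$$
Hence (ii) holds, with covariance $\bar c\,D(\lambda)\,\mathrm{Id}$.

\medskip\noindent\textbf{Step 3: The bound $\bar c\,D(\lambda)\leq2\lambda$.}
On a finite graph, eliminating one vertex $i$ adds to $W_{j,k}$ a weight of mean $W_{j,i}W_{i,k}/\sum_{l\neq i}W_{i,l}$. This is the star-mesh transformation, which does not increase the Dirichlet energy of a function. By induction, for every $S\subset V$ and every function $f$ on $V$,
$$\sum_{\{j,k\}\subset S}\E[\check W_{j,k}]\,|f(j)-f(k)|^2\leq\sum_eW_e|\nabla_ef|^2 .$$

Take the torus of side $M$, and attach to each vertex $x$ a leaf $x'$ with weight $h$. Let $S$ be the set of leaves and $f(x')=f(x)=e^{2\pi ix_1/M}$. By Lemma \ref{lem:hit}(i), $\E[\check W_{x',y'}]=h\,\P_x(Y_{T_h}=y)$ for the VRJP on the torus. So
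$$\frac h2\,\E_0|f(Y_{T_h})-1|^2\leq\lambda|e^{2\pi i/M}-1|^2 .$$
Multiply by $M^2$ and let $M\to\infty$. By Fatou's lemma, the first coordinate of the VRJP on $\Z^d$ satisfies
$$\int_0^\infty e^{-t}\,h\,\E_0^\lambda\big[(Y^{(1)}_{t/h})^2\big]dt\leq2\lambda .$$
Now let $h\to0$. Step 2 and Fatou's lemma give $\bar c\,D(\lambda)\leq2\lambda$.

\medskip\noindent\textbf{Step 4: Proof of (iii).}
We have $\E\sqrt{\psi(0)}\leq\E\sqrt{\psi_{B_n}(0)}$. The right-hand side is continuous in $\lambda$. At $\lambda_c$ it tends to $0$ as $n\to\infty$, by Theorem \ref{thm:critical} and Proposition \ref{prop:SZ}. Hence $\E\sqrt{\psi(0)}\to0$ as $\lambda\downarrow\lambda_c$. By the Cauchy--Schwarz inequality,
$$1=\E[\psi(0)]\leq\E\sqrt{\psi(0)}+\bar c^{\,1/2}\,\E\big[(2\beta_0)^{-1};\,\psi(0)>1\big]^{1/2}.$$
The last expectation tends to $0$, since $(2\beta_0)^{-1}$ is bounded in $L^2$. Thus $\bar c\to\infty$, and (iii) follows from Step 3.
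\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dos}]
Let $\varphi=\psi_{B_n}$ and $t\geq1$. Call $x\in B_n$ bad if $\varphi\notin[1/t,t]$ at $x$ or at one of its neighbours. By Theorem \ref{thm:moments}, this has probability at most $C_pt^{-p}$ for every $p>0$. Let $f$ be supported on the vertices of $B_n$ which are not bad. By \eqref{ground},
\begin{equation}\label{quotient}
\lambda t^{-4}\frac{\langle f,-\Delta f\rangle}{\langle f,f\rangle}\leq\frac{\langle\varphi f,H_\beta\varphi f\rangle}{\langle\varphi f,\varphi f\rangle}\leq\lambda t^4\frac{\langle f,-\Delta f\rangle}{\langle f,f\rangle}.
\end{equation}

These functions form a subspace whose codimension is the number of bad vertices. The integrated density of states of $-\Delta$ is at most $CE^{d/2}$. So the min-max principle gives $N(E)\leq C(t^4E)^{d/2}+C_pt^{-p}$. Taking $t=E^{-\varepsilon}$ and $p$ large, we obtain $N(E)\leq C_\varepsilon E^{(1-4\varepsilon)d/2}$ for $E\leq1$.

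For the lower bound, pack $B_n$ with disjoint non-adjacent cubes of side $m$, and take $t=m^\varepsilon$. For large $m$, each cube has no bad vertex with probability at least $1/2$. By \eqref{quotient}, such a cube supports a function whose Rayleigh quotient for $H_\beta$ is at most $Cm^{4\varepsilon-2}$. Functions in different cubes are orthogonal, also for the form of $H_\beta$. Hence $N(Cm^{4\varepsilon-2})\geq m^{-d}/C$. Letting $\varepsilon\to0$ in the two bounds proves the theorem.
\end{proof}

\section{Half-spaces and slabs}\label{sec:slab}

Near a boundary, the environment is not stationary, so Step 3 of the proof of Proposition \ref{prop:local} is not available. We replace it by a consequence of Theorem \ref{thm:moments}. For $m\leq R$, let $\mathcal H(m,R)$ be the event that any two positive solutions $u,v$ of $H_\beta u=0$ on $B_R$ satisfy
$$\max_{B_m}(u/v)\leq2\min_{B_m}(u/v).$$
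In model (V), this event depends only on $\beta_{B_R}$.

\begin{lem}\label{lem:harnack}
In model {\rm(V)} with $\lambda>\lambda_c$, for each $m$, $\P(\mathcal H(m,R))\to1$ as $R\to\infty$.
\end{lem}

\begin{proof}
If $H_\beta u=0$ on $\Z^d$, then $u/\psi$ is harmonic for the conductances $c_{x,y}=\lambda\psi(x)\psi(y)$. By \cite[Theorem 1.3]{ADS2}, positive harmonic functions in a large ball satisfy a Harnack inequality in the ball of half the radius. The constant is controlled by the averages of $c_e^p$ and $c_e^{-q}$ over the ball, where $p,q>1$ and $1/p+1/q<2/d$. By Theorem \ref{thm:moments} and the ergodic theorem, these averages stay bounded for balls centred at $0$. Hence, almost surely, positive harmonic functions on $\Z^d$ are constant, and every positive solution $u$ is a multiple of $\psi$.

The events $\mathcal H(m,R)$ increase with $R$. Suppose that they all fail, and normalize the corresponding solutions $u_R,v_R$ to be $1$ at the origin. By \eqref{ground}, they are locally bounded above and below. Along a subsequence they converge to two positive solutions on $\Z^d$ which are not proportional. This has probability zero.
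\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slab}]
The inequality $\lambda_c(\Omega)\geq\lambda_c$ follows from Poudevigne's monotonicity \cite{Pou,BLPS}. Fix $\lambda>\lambda_c$. Let $\Omega_0$ be $\Z^{d-1}\times\Z_+$, or $\Z^{d-1}\times\{0\}$ if $d\geq4$. In both cases, simple random walk on $\Omega_0$ is transient and $z+\Omega_0\subset\Omega_0$ for $z\in\Omega_0$. It suffices to show that the VRJP on $\Omega=\Omega_0+B_n$ is almost surely transient for all large $n$.

Choose $\eta$, supported in $B_r$, with $\capa_0^\lambda(\eta)\geq8$. Let $\capa_h^\Omega$ be the analogue of $\capa_h^\lambda$ for the VRJP on $\Omega$, and set
$$F(h)=\inf_{z\in\Omega_0}\capa_h^\Omega(\eta^z).$$
The function $F$ is continuous on $(0,1]$, because the law of $T_h$ is continuous in total variation. The construction of Lemma \ref{lem:env}, with $\Omega\cap B_M$ in place of the torus, gives an environment $(\beta,\varphi)$ on $\Omega$. It satisfies $H_\beta\varphi=h$ and points (ii)--(iv), with $\capa_h^\Omega$ in (iii). We define $g$ and $k_\Lambda$ as before.

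\medskip\noindent\textbf{Step 1: Returns from far away.}
We claim that for every $\varepsilon>0$ there is $R$ with the following property. If $n>R$, $h\in(0,1]$ and $F(h)\geq5$, then the conclusion of Proposition \ref{prop:local} holds on $\Omega$ for the boxes centred at any $z\in\Omega_0$. The estimates below are uniform in $z$, $n$ and $h$, and we translate $z$ to the origin.

By \eqref{compare} and \eqref{mellin}, applied to $\varphi$ with $q=4$, we have $\E[\varphi(x)^{-2}]\leq C$ on $\Omega_0$. So $\E[1/c_e]\leq C$ for the edges of $\Omega_0$. By \eqref{ground}, $1/\varphi(y)$ is tight for each fixed $y$, and so $\varphi(y)$ is uniformly integrable. Since $\Omega_0$ is transient, there are unit flows in $\Omega_0$, from probability measures $\mu_m$ on $B_m\cap\Omega_0$ to infinity, whose energies tend to $0$. By \eqref{var} and the Cauchy--Schwarz inequality, $\E\langle\mu_m,g\mu_m\rangle\to0$ as $m\to\infty$.

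Let $r\leq m\leq R_1<n$. Write $\varphi=v+hG_{B_{R_1}}\one$, where $v$ is a positive solution of $H_\beta v=0$ on $B_{R_1}$. For each $y$, the function $\varphi\,k_{B_{R_1}}(\cdot,y)$ is another such solution. Suppose that
\begin{equation}\label{event}
\mathcal H(m,R_1)\text{ holds, and }hG_{B_{R_1}}\one\leq\varphi/2\text{ on }B_m .
\end{equation}
Then $k_{B_{R_1}}$ varies by a factor at most $4$ in each variable on $B_m$. Hence, for $x,y\in B_r$,
\begin{equation}\label{sixteen}
k_{B_{R_1}}(x,y)\leq16\langle\mu_m,k_{B_{R_1}}\mu_m\rangle\leq16\langle\mu_m,g\mu_m\rangle .
\end{equation}

By \eqref{density}, the law of $\beta_{B_{R_1}}$ does not depend on $z$ or $n$, and as $h\to0$ it converges in total variation to its law on $\Z^d$. Choose $m$ large, then $R_1$ large by Lemma \ref{lem:harnack}, then $h_0$ small. For $h\leq h_0$, the probability of \eqref{event} is then as close to $1$ as we wish. So \eqref{return} and \eqref{sixteen} prove the claim for $h\leq h_0$, with any $R\geq R_1$. To cover $h\geq h_0$, take $R$ so large that the VRJP on $\Z^d$, started in $B_r$, leaves $B_R$ before $T_{h_0}$ with probability at most $\varepsilon$.

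\medskip\noindent\textbf{Step 2: Conclusion.}
Take $\varepsilon=1/|\eta|$ and $n>R$. The processes on $\Omega$ and on $\Z^d$ agree until they leave $z+B_R$. As in the proof of Theorem \ref{thm:critical}, $F(h)\geq5$ implies $F(h)\geq\capa^\lambda_{B_R}(\eta)-1\geq7$. Moreover $F(1)\geq7$ for large $n$. By continuity, $F\geq7$ on $(0,1]$.

Letting $h\to0$, we get $\capa_U(\eta)\geq7$ in $\Omega$ for every finite $U\supset B_r$. By Proposition \ref{prop:key}, the limit of the martingale on $\Omega$ satisfies $\E[e^{-t\langle\eta,\psi\rangle}]\leq t^{-7}$ for $t\geq1$. So $\psi>0$ almost surely, and the VRJP on $\Omega$ is almost surely transient by Proposition \ref{prop:SZ}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADS1} S. Andres, J.-D. Deuschel, M. Slowik. Invariance principle for the random conductance model in a degenerate ergodic environment. \emph{Ann. Probab.} 43, 2015.
\bibitem{ADS2} S. Andres, J.-D. Deuschel, M. Slowik. Harnack inequalities on weighted graphs and some applications to the random conductance model. \emph{Probab. Theory Related Fields} 164, 2016.
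\bibitem{ACK} O. Angel, N. Crawford, G. Kozma. Localization for linearly edge reinforced random walks. \emph{Duke Math. J.} 163, 2014.
\bibitem{USF} I. Benjamini, R. Lyons, Y. Peres, O. Schramm. Uniform spanning forests. \emph{Ann. Probab.} 29, 2001.
\bibitem{BLPS} Q. Berger, A. Legrand, R. Poudevigne, C. Sabot. A random polymer approach to the weak disorder phase of the vertex reinforced jump process. arXiv:2503.10209.
\bibitem{DRRZ} M. Disertori, V. Rapenne, C. Rojas-Molina, X. Zeng. Phase transition in the integrated density of states of the Anderson model arising from a supersymmetric sigma model. arXiv preprint, 2022.
\bibitem{DST} M. Disertori, C. Sabot, P. Tarr\`es. Transience of edge-reinforced random walk. \emph{Comm. Math. Phys.} 339, 2015.
\bibitem{DS} M. Disertori, T. Spencer. Anderson localization for a supersymmetric sigma model. \emph{Comm. Math. Phys.} 300, 2010.
\bibitem{DSZ} M. Disertori, T. Spencer, M. R. Zirnbauer. Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model. \emph{Comm. Math. Phys.} 300, 2010.
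\bibitem{Ger} T. Gerard. Representations of the Vertex Reinforced Jump Process as a mixture of Markov processes on $\Z^d$ and infinite trees. arXiv:1903.10037.
\bibitem{Gri} G. Grimmett. \emph{Percolation}, second edition. Springer, 1999.
\bibitem{JL} S. Junk, H. Lacoin. Strong disorder and very strong disorder are equivalent for directed polymers. arXiv preprint, 2024.
\bibitem{LW} G. Letac, J. Weso\l owski. Multivariate reciprocal inverse Gaussian distributions from the Sabot--Tarr\`es--Zeng integral. \emph{J. Multivariate Anal.} 175, 2020.
\bibitem{LSS} T. M. Liggett, R. H. Schonmann, A. M. Stacey. Domination by product measures. \emph{Ann. Probab.} 25, 1997.
\bibitem{Pou} R. Poudevigne. Monotonicity and phase transition for the VRJP and the ERRW. \emph{J. Eur. Math. Soc.} 26, 2024. Theorem numbers refer to arXiv:1911.02181.
\bibitem{PW} R. Poudevigne, P. Wildemann. $\mathbb H^{2|2}$-model and Vertex-Reinforced Jump Process on regular trees: infinite-order transition and an intermediate phase. arXiv:2309.01221.
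\bibitem{Rap} V. Rapenne. About the asymptotic behaviour of the martingale associated with the Vertex Reinforced Jump Process on trees and $\Z^d$. arXiv:2207.12683.
\bibitem{RS} V. Rapenne, C. Sabot. A continuous random operator associated with the Vertex Reinforced Jump Process on the circle and the real line. arXiv preprint, 2023.
\bibitem{ST} C. Sabot, P. Tarr\`es. Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model. \emph{J. Eur. Math. Soc.} 17, 2015.
\bibitem{STZ} C. Sabot, P. Tarr\`es, X. Zeng. The Vertex Reinforced Jump Process and a random Schr\"odinger operator on finite graphs. \emph{Ann. Probab.} 45, 2017.
\bibitem{SZ} C. Sabot, X. Zeng. A random Schr\"odinger operator associated with the Vertex Reinforced Jump Process on infinite graphs. \emph{J. Amer. Math. Soc.} 32, 2019.
\end{thebibliography}
\end{document}
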